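\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\ch}{\mathbf{c}}

\title{The flat closing problem for flats of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ act properly and co-compactly on a $\CAT(0)$ complex $X$ made of alcoves of a simply laced affine Weyl group of rank $d\geq 2$, for example a complex of equilateral triangles. We classify the invariant measures on the space of $d$--flats that have positive entropy in an irreducible set of directions: they are sums of uniform measures of periodic Euclidean buildings lying in $X$. It follows that if $X$ contains a thick irreducible building of dimension $d$, then it contains a periodic one, and $\Gamma$ contains $\ZZ^d$. In dimension two, sufficiently fast growth of flats has the same consequence.
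\end{abstract}

\section{Introduction}

In 2003, Einsiedler and Katok~\cite{EK03} established a rigidity property of the flats of locally symmetric spaces. Its simplest case reads as follows. Let $\Gamma<\mathrm{SL}_3(\RR)$ be a lattice and let $m$ be a probability measure on $\Gamma\backslash \mathrm{SL}_3(\RR)$ which is invariant and ergodic under the positive diagonal group. If all non-trivial elements of that group have positive entropy, then $m$ is the Haar measure. For other local fields see \cite{EK05,ELM20}.

Their proof has two parts. An entropy computation shows that the conditional measures along the root groups are independent of each other. The commutator relations then turn independence into invariance. We show that, when no ambient group is available, non-positive curvature can take the place of the commutator relations. Our motivation is a question of Gromov~\cite[Section~6.$B_3$]{Gro93}.

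\begin{definition}
Let a discrete group $\Gamma$ act properly and co-compactly on a $\CAT(0)$ space $X$. A \textbf{$d$--flat} is an isometric copy of $\RR^d$ in $X$. A subset of $X$ is \textbf{periodic} if it is compact modulo its stabilizer in $\Gamma$.
\end{definition}

\begin{problem}[The flat closing problem]
If $X$ contains a $d$--flat, must $\Gamma$ have a subgroup isomorphic to $\ZZ^d$?
\end{problem}

The answer is positive for symmetric spaces (Prasad--Raghunathan~\cite{PR72}), for real analytic manifolds (Bangert--Schroeder~\cite{BS91}), for geodesically complete products with $d$ factors (Caprace--Zadnik~\cite{CZ13}) and for buildings (Ciobotaru~\cite{Cio14}). In general it is negative (Martelli~\cite{Mar25}; see also the aperiodic tilings of Kari--Papasoglu~\cite{KP99}). These positive results all assume a special structure on the whole of $X$. We assume instead that flats are abundant, and we deduce that they assemble into a periodic building.

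\begin{definition}\label{def:model}
Let $\Phi\subset\RR^d$ be a root system of type $A_d$, $D_d$ or $E_d$, with $d\geq2$. Write $\alpha(x)=\langle\alpha,x\rangle$. The \textbf{walls} $\{\alpha=i\}$, for $\alpha\in\Phi$ and $i\in\ZZ$, cut $\RR^d$ into \textbf{alcoves} and define a Coxeter complex $\Sigma$. A $d$--dimensional piecewise Euclidean simplicial complex is \textbf{modelled on $\Sigma$} if its $d$--simplices are isometric to alcoves, and any two of them with a common facet are isometric by a map fixing that facet.

Throughout, $X$ is a $\CAT(0)$ complex modelled on $\Sigma$, and $\Gamma$ is a discrete group acting properly and co-compactly on $X$ by simplicial isometries. A \textbf{sub-building} of $X$ is a convex subset which is a thick, irreducible, simplicial Euclidean building of dimension $d$. Its chambers may consist of several simplices of $X$. It has \textbf{order} $q$ if each of its panels lies in $q+1$ chambers.
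\end{definition}

For $d=2$ these are all $\CAT(0)$ complexes of equilateral triangles. Our first result closes up flats that lie in a building, with no invariance assumption on that building.

\begin{theorem}\label{thm:A}
If $X$ contains a sub-building, then it contains a periodic sub-building. In particular $\Gamma$ contains $\ZZ^d$.
\end{theorem}

The second result needs only a count of flats. Let $d=2$. Let $N(n)$ be the number of $\Gamma$--orbits of simplicial rhombi with sides of $n$ edges which lie in a flat. Let $M(n)$ be the largest number of flat strips, $n$ rows of triangles wide, that are bounded by one and the same line. Put
\[
\rho_{\rm rh}=\limsup_n N(n)^{1/n},\qquad \rho_{\rm st}=\inf_n M(n)^{1/n}.
\]

\begin{theorem}\label{thm:B}
Let $d=2$. If $\rho_{\rm rh}>\rho_{\rm st}^2$, then $X$ contains a periodic sub-building, and so $\Gamma$ contains $\ZZ^2$. Moreover $\rho_{\rm rh}=q^{4/e}$ for some periodic sub-building of order $q$ whose chambers have sides of $e$ edges.
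\end{theorem}

If every edge lies in at most $K$ triangles, then $\rho_{\rm st}\leq K-1$ and $\rho_{\rm rh}\leq(K-1)^4$. For $K=3$, for instance, $\rho_{\rm rh}$ never lies strictly between $4$ and $16$. This restricts the complexes of intermediate rank in the sense of Barr\'e--Pichot~\cite{BP07}.

Both theorems come from a classification of measures.

\begin{definition}
A \textbf{marked flat} is a simplicial isometric embedding $a\colon\Sigma\to X$. The space $\cF$ of marked flats carries commuting actions of $\Gamma$ and of the root lattice $\Lambda$, the latter by precomposition with translations. An \textbf{invariant measure} is a non-zero Radon measure $m$ on $\cF$ preserved by both actions.

For $H=\{\alpha\leq i\}$, let $m^H_a$ be the conditional measure of $m$ on the marked flats that agree with $a$ on $H$. Let $\Psi(a)$ be the set of roots $\alpha$ such that, for some $i$, this measure is not a point mass. We say that $a$ \textbf{branches irreducibly} if $\Psi(a)\not\subset V\cup V^\perp$ for every subspace $0\neq V\subsetneq \RR^d$. For $d=2$ this means that $\Psi(a)$ contains two non-parallel roots.
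\end{definition}

A sub-building $B$ of order $q$ carries a \textbf{uniform measure}. It lives on the type-preserving charts of $B$, regarded as marked flats. Under it all chambers have equal weight, and a chart is continued across a wall of $B$ in each of the $q$ possible ways with equal probability.

\begin{theorem}[See Theorem~\ref{thm:main}]\label{thm:C}
An invariant measure for which almost every marked flat branches irreducibly is a countable linear combination of uniform measures of periodic sub-buildings.
\end{theorem}

\begin{remark}
To our knowledge, Theorem~\ref{thm:C} is new even when $X$ is an exotic $\tilde A_2$--building. For the dynamics of the uniform measure on such buildings see \cite{BCL19,LW26}. Irreducibility cannot be dropped from this kind of statement: a product of two trees, with a product of free groups acting, carries all products of invariant measures of the two geodesic flows. We do not treat root systems that are not simply laced.
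\end{remark}

The proof has three stages. The first is the independence of the branchings along different walls. Here we adapt the product structure of \cite{EK03,EK05}. The second shows that, because links have girth $2\pi$, independent branchings must form projective planes, and hence a random sub-building. Ballmann--Brin~\cite{BB95} also obtain buildings from an invariant measure, namely the Liouville measure of a two-dimensional complex of higher rank. In our case the measure is arbitrary, and $X$ may well have rank one. The third stage proves that the random sub-building is periodic. It plays a spectral gap against the vanishing of transverse entropy. The use of a spectral gap to close orbits is suggested by \cite{EMV09}.

\section{Preliminaries}

We normalize $\langle\alpha,\alpha\rangle=2$. For non-proportional roots we then have $\langle\alpha,\beta\rangle\in\{0,\pm1\}$, and $\alpha+\beta$ is a root exactly when $\langle\alpha,\beta\rangle=-1$. Also $\alpha(\Lambda)=\ZZ$. Every $d$--flat of $X$ is a union of $d$--simplices, and adjacent ones are mirror images. It is therefore the image of a marked flat.

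\begin{definition}
Write $H_\alpha(i)=\{\alpha\leq i\}$ for $i\in\ZZ$. A \textbf{polytope} is an intersection of such half-spaces with non-empty interior, that is, a convex union of alcoves. The \textbf{hull} of a set is the smallest polytope containing it. We let $p_\alpha(P)\in\ZZ\cup\{\infty\}$ be the least $i$ with $P\subset H_\alpha(i)$. A polytope is \textbf{wide} if it contains a translate of a Weyl chamber of $\Phi$.

Suppose that $P\subset H=H_\alpha(i)$ has a facet in $\partial H$, and let $c$ be an alcove adjacent to $P$ across this facet. Let $P^\alpha$ be the hull of $P\cup c$. Passing from $P$ to $P^\alpha$ is a \textbf{step} across $\partial H$.
\end{definition}

A step raises $p_\alpha$ by one and leaves the other $p_\beta$ unchanged, since $H$ is the only half-space that contains $P$ and not $c$. Suppose that $P\subset P'$ have finite $p_\alpha$ for the same roots. Then $P'$ is reached from $P$ by steps, of which $p_\alpha(P')-p_\alpha(P)$ are in direction $\alpha$.

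If two marked flats agree on an alcove, then the set where they agree is a polytope, by uniqueness of geodesics. Hence \emph{$a|_{P^\alpha}$ is determined by $a|_P$ and $a(c)$}, for any choice of $c$ along the facet.

Let $m$ be a $\Gamma$--invariant Radon measure on $\cF$. For $f\colon P\to X$ put $[f]=\{a : a|_P=f\}$. For a $\Gamma$--invariant function $\varphi$ put
\[
\EE\varphi=\sum_f \frac1{|\Gamma_f|}\int_{[f]}\varphi\,dm .
\]
Here $f$ runs over representatives of the finitely many $\Gamma$--orbits of restrictions to a fixed bounded polytope, and $\Gamma_f$ is the pointwise stabilizer of the image of $f$. This is the integral over the compact space $\Gamma\backslash\cF$. It does not depend on the polytope, and it is preserved by every translation preserving $m$. We always scale $m$ so that $\EE1=1$.

Let $m^P_a$ be the conditional measure of $m$ given $a|_P$. When $P'$ is reached from $P$ by finitely many steps, set
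\[
\Ent(P'|P)=\EE\big(-\log m^P_a[a|_{P'}]\big).
\]
Computing $\EE$ with a polytope inside $P$, we see that this is an ordinary conditional entropy. It satisfies the chain rule and is concave in $m$. For bounded $P$ it equals $\Ent(P')-\Ent(P)$, where $\Ent(P)=\EE(-\log m[a|_P])$.

For $H=H_\alpha(i)$, let $\pi_H(a)$ be the law under $m_a^H$ of the image of an alcove adjacent to $H$. Up to relabelling, it does not depend on the alcove. Let $k_H(a)$ be the size of its support, and let $h_H=\Ent(H^\alpha|H)$. Almost surely, $\alpha\in\Psi(a)$ if and only if $k_{H_\alpha(i)}(a)\geq2$ for some $i$. If $m$ is invariant, then $h_H$ depends only on $\alpha$, and we call it $h_\alpha$.

In the next two lemmas, $m$ is preserved by $\Gamma$ and by a finite index subgroup of $\Lambda$.

\begin{lemma}\label{lem:inv}
Let $Y\subset\cF$ be a Borel set invariant under $\Gamma$ and under a finite index subgroup of $\Lambda$, and let $P$ be wide. Up to a null set, $Y$ depends only on $a|_P$. Consequently, restricting $m$ to $Y$ does not change $m^P_a$ for almost every $a\in Y$.
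\end{lemma}

\begin{proof}
Approximate the indicator of $Y$ in $L^1(\EE)$ by a $\Gamma$--invariant function of $a|_K$, with $K$ bounded. Then move $K$ into $P$ by a translation preserving both $m$ and $Y$.
\end{proof}

\begin{lemma}\label{lem:facet}
For a step from $P$ across $\partial H$ we have $\Ent(P^\alpha|P)\geq h_H$. Equality holds if and only if the law of the new alcove given $a|_P$ is almost surely $\pi_H(a)$. If $P$ contains the intersection of $H$ with a ball of radius $r$ centred on $\partial H$, then $\Ent(P^\alpha|P)-h_H$ is bounded by a function of $r$ that tends to $0$.
\end{lemma}

\begin{proof}
The two quantities are the entropies of $a(c)$ conditioned on $a|_P$ and on $a|_H$. This gives the first two assertions. For the last, take $c$ near the centre of the ball and apply martingale convergence. Up to the translations preserving $m$, there are only finitely many pairs $(H,c)$.
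\end{proof}

We use the local characterization of buildings. Recall that a chamber system has Coxeter type $W$ if its residues of rank two are generalized polygons of the gonality prescribed by $W$.

\begin{theorem}[Tits~\cite{Tit81}; see {\cite[Chapter~4]{Ron89}}]\label{thm:tits}
Let $\cC$ be a connected chamber system of Coxeter type $W$ and finite rank.
\begin{enumerate}
\item[(i)] Suppose there is a chamber such that any two galleries of reduced type issuing from it, with the same end, have types representing the same element of $W$. Then $\cC$ is a building.
\item[(ii)] If all spherical residues of rank three are buildings, then the universal $2$--cover of $\cC$ is a building.
\end{enumerate}
\end{theorem}

\section{The proof of the main theorem}

In this section $m$ is an invariant measure. We begin by showing that a wide polytope predicts the next alcove as well as a whole half-space does.

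\begin{proposition}\label{prop:product}
\begin{enumerate}
\item[(i)] For a step from a wide polytope $P$ across $\partial H$, the law of the new alcove given $a|_P$ is almost surely $\pi_H(a)$.
\item[(ii)] We have $\sum_{\alpha\in\Phi}h_\alpha\,\alpha=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $C$ be a Weyl chamber with a translate in $P$, and let $\Phi^+$ be the set of roots that are non-positive on $C$. Let $\mathcal P$ be the family of polytopes whose $p_\alpha$ is finite exactly for $\alpha\in\Phi^+$. If (i) holds for a polytope, it holds for all larger polytopes inside $H$. Replacing $P$ by the hull of $c'+C$, where $c'\subset P$ is the neighbour of the new alcove, we may assume that $P\in\mathcal P$.

For $P\subset P'$ in $\mathcal P$, put
\[
\delta(P',P)=\Ent(P'|P)-\sum_{\alpha\in\Phi^+}\big(p_\alpha(P')-p_\alpha(P)\big)h_\alpha .
\]
This quantity is additive along chains and invariant under $\Lambda$. It is non-negative by Lemma~\ref{lem:facet}. Fix $\tau\in\Lambda$ with $\alpha(\tau)\geq1$ for all $\alpha\in\Phi^+$. For $P\subset P'$ we have
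\[
\delta(P'+\tau,P')+\delta(P',P)=\delta(P'+\tau,P+\tau)+\delta(P+\tau,P).
\]
Any two members of $\mathcal P$ lie in a third, so $\delta(P+\tau,P)$ does not depend on $P$.

We evaluate it on $P_R=\bigcap_{\alpha\in\Phi^+}H_\alpha(R)$. The number of steps from $P_R$ to $P_R+\tau$ does not depend on $R$. At the point $R\alpha/2$ the root $\alpha$ takes the value $R$, and every other root takes a value at most $R/2$. So each of these steps satisfies the last hypothesis of Lemma~\ref{lem:facet}, with a radius tending to infinity with $R$. Hence $\delta(P+\tau,P)=0$ for all $P\in\mathcal P$. Since $P\subset P^\alpha\subset P+\tau$, we get $\delta(P^\alpha,P)=0$, and Lemma~\ref{lem:facet} gives (i).

(ii) Let $K_R=\bigcap_{\alpha\in\Phi}H_\alpha(R)$. Take $\tau\in\Lambda$, and let $K'$ be the hull of $K_R\cup(K_R+\tau)$. Since $\Ent(K_R)=\Ent(K_R+\tau)$, we have $\Ent(K'|K_R)=\Ent(K'|K_R+\tau)$. As $R\to\infty$, Lemma~\ref{lem:facet} turns this into
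\[
\sum_{\alpha(\tau)>0}\alpha(\tau)h_\alpha=\sum_{\alpha(\tau)<0}|\alpha(\tau)|h_\alpha .\qedhere
\]
\end{proof}

The next lemma is our substitute for the commutator relations. Let $\alpha,\beta$ be roots with $\langle\alpha,\beta\rangle\in\{0,-1\}$. Let $F$ be a simplex of codimension two in $\{\alpha=i,\ \beta=j\}$. Let $Q\subset H_\alpha(i)\cap H_\beta(j)$ be a wide polytope containing the alcove $c\supset F$ of this quadrant. The link of $F$ is a cycle of length four or six. Let $L$ be the union of those of its images that have positive probability under $m^Q_a$. It is a subgraph of the link of $a(F)$.

\begin{lemma}\label{lem:link}
The following hold for almost every $a$.
\begin{enumerate}
\item[(i)] If $\alpha\perp\beta$, then $L$ is a complete bipartite graph.
\item[(ii)] Let $\gamma=\alpha+\beta$ be a root. Write $k_\alpha,k_\beta,k_\gamma$ for the values of $k_H(a)$ at $H_\alpha(i)$, $H_\beta(j)$, $H_\gamma(i+j)$. If $k_\alpha\geq2$, then $k_\gamma\geq k_\beta$. If all three numbers equal $q\geq2$, then $\pi_{H_\gamma(i+j)}(a)$ is uniform and $L$ is the incidence graph of a projective plane of order $q$.
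\end{enumerate}
\end{lemma}

\begin{proof}
We work under $m^Q_a$. The alcove $c$ gives a fixed edge $vw$ of $L$. The step across $\{\alpha=i\}$ chooses a neighbour $x$ of $v$, and the step across $\{\beta=j\}$ chooses a neighbour $y$ of $w$. By Proposition~\ref{prop:product}, the law of $y$ given $x$ is its law given $a|_Q$ alone. So $x$ and $y$ are independent. In case (i) the cycle is $v,x,y,w$, and the assertion follows.

In case (ii) the cycle is $v,x,z,z',y,w$. A third step, across $\{\gamma=i+j\}$, chooses $z$, or equivalently $z'$. This step can already be made once $x$ is chosen. By Proposition~\ref{prop:product}, the law of $z$ given $(x,y)$ is therefore a law $\lambda_x$ that does not depend on $y$. Let $Z_x$ be its support. Likewise $z'$ has a law $\lambda'_y$, with support $Z'_y$, that does not depend on $x$. For each pair $(x,y)$, the edges $zz'$ form a perfect matching of $Z_x$ with $Z'_y$ that carries $\lambda_x$ to $\lambda'_y$. All these sets thus have $k_\gamma$ elements.

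The edges of $L$ have length $\pi/3$, and the link of $a(F)$ is $\CAT(1)$. So $L$ has no cycle of fewer than six edges. In particular $v$, $w$, the values of $x$ and $y$, and the elements of the various $Z_x$ and $Z'_y$ are pairwise distinct.

Suppose that $k_\alpha\geq2$. Take two values $x\neq\tilde x$ and a vertex $z\in Z_x$. For each $y$, the matchings $Z_x\to Z'_y\to Z_{\tilde x}$ send $z$ to a vertex $z_y$ with $\lambda_{\tilde x}(z_y)=\lambda_x(z)$. Two values of $y$ with the same $z_y$ would give a cycle of four edges. Hence $k_\beta\leq k_\gamma$. In the case of equality the $z_y$ exhaust $Z_{\tilde x}$, so $\lambda_{\tilde x}$ is uniform.

If all three numbers equal $q$, then $L$ is bipartite and $(q+1)$--regular. It has $q^2+q+1$ vertices of each colour and girth at least six. It is therefore the incidence graph of a projective plane.
\end{proof}

From now on, almost every marked flat branches irreducibly. We next locate the walls along which it branches.

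\begin{proposition}\label{prop:walls}
For almost every $a$, the set $\Psi(a)$ is an irreducible root system of rank $d$. There are $o\in\RR^d$ and integers $e\geq1$, $q\geq2$ such that
\[
k_{H_\alpha(i)}(a)=\begin{cases} q&\text{if }\alpha\in\Psi(a)\text{ and }i\in\alpha(o)+e\ZZ,\\ 1&\text{otherwise.}\end{cases}
\]
Moreover all the laws $\pi_H(a)$ are uniform on their supports.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:inv} we may restrict $m$ so that $\Psi(a)=\Psi$ is constant. Then $h_\alpha>0$ exactly for $\alpha\in\Psi$. Put $I_\alpha=\{i : k_{H_\alpha(i)}(a)\geq2\}$. Lemma~\ref{lem:link} gives
\begin{equation}\label{eq:sum}
I_\alpha+I_\beta\subset I_{\alpha+\beta}\qquad\text{whenever }\alpha+\beta\in\Phi .
\end{equation}
So a root that is the sum of two elements of $\Psi$ lies in $\Psi$. The same holds for a root that is a sum of $n$ elements of $\Psi$. Indeed, if $n\geq2$ is minimal, then no two summands have a negative inner product, and the sum has squared length at least $2n>2$.

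By Proposition~\ref{prop:product}(ii), the elements of $\Psi$ satisfy a linear relation with positive coefficients, which can be taken to be integers. Hence $\Psi=-\Psi$, and $\Psi$ is a root system. It is irreducible of rank $d$ by hypothesis.

For $\alpha\in\Psi$, Poincar\'e recurrence shows that $I_\alpha$ is unbounded in both directions. Let $T_\alpha=\{n\in\ZZ: I_\alpha+n\subset I_\alpha\}$. Take $\beta\in\Psi$ with $\langle\alpha,\beta\rangle=-1$. Two applications of \eqref{eq:sum} give $I_\beta+I_{-\beta}\subset T_\alpha$. The monoid $T_\alpha$ thus has elements of both signs, so it is a non-zero subgroup of $\ZZ$. It follows that
\[
T_{\pm\beta}\subset I_{\pm\beta}-I_{\pm\beta}\subset T_\alpha .
\]
By symmetry and irreducibility, all the $T_\alpha$ equal one group $e\ZZ$. Each $I_\alpha$ is then a coset of $e\ZZ$, we have $I_{-\alpha}=-I_\alpha$, and \eqref{eq:sum} is an equality for $\alpha,\beta\in\Psi$. Choose $o$ with $\alpha(o)\in I_\alpha$ for the simple roots of $\Psi$. Induction on the height gives $I_\alpha=\alpha(o)+e\ZZ$ for all $\alpha\in\Psi$.

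Finally, consider two of these walls that are neither parallel nor orthogonal. Their intersection lies in three such walls, which bound six half-spaces. The six roots form a hexagon in which each root is the sum of its two neighbours. By Lemma~\ref{lem:link}, each of the six numbers $k_H(a)$ is at least as large as its neighbours. So they are all equal, and the six laws are uniform. As $\Psi$ is irreducible of rank at least two, the common value $q$ is the same for all these walls.
\end{proof}

Call the walls in Proposition~\ref{prop:walls} \textbf{thick}. They are the walls of an irreducible, simply laced affine Weyl group $W'$, with Coxeter complex $\Sigma'$. We reserve the word \textbf{chamber} for the maximal simplices of $\Sigma'$. We fix a chamber $\sigma_0$, and let $S$ be the corresponding generating set of $W'$.

There are countably many possibilities for $(W',q)$. We fix one, and let $m_0$ be the restriction of $m$ to the corresponding set. It is invariant under $\Gamma$ and under $\Lambda'=W'\cap\Lambda$, which has finite index in $\Lambda$. By Lemma~\ref{lem:inv}, Proposition~\ref{prop:product}(i) and Lemma~\ref{lem:link} remain valid for $m_0$. Until the proof of Theorem~\ref{thm:main}, all probabilistic notions refer to $m_0$.

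A step from a wide polytope across a wall that is not thick has only one outcome. This gives the following fact.
\begin{quote}
$(*)$\quad If $P$ is wide, then $a|_P$ almost surely determines $a$ on the smallest convex union of chambers containing $P$.
\end{quote}

Let $\Omega$ be the set of sub-buildings of type $W'$ and order $q$ whose apartments are isometric to $\Sigma'$, each equipped with a type function. A \textbf{chart} of $\omega\in\Omega$ is a type-preserving isometry from $\Sigma'$ onto an apartment of $\omega$. We only consider those $\omega$ whose charts are marked flats.

\begin{proposition}\label{prop:building}
There is a measurable map $a\mapsto\omega(a)\in\Omega$, defined almost everywhere, such that $a$ is a chart of $\omega(a)$. It is $\Gamma$--equivariant and $\Lambda'$--invariant. For every wide polytope $P$, the restriction $a|_P$ determines $\omega(a)$, and $m^P_a$ is the uniform measure on the charts of $\omega(a)$ that extend $a|_P$.
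\end{proposition}

\begin{proof}
\emph{A chamber system.} Fix a Weyl chamber $C$ of $\Psi$. For a chamber $\sigma$, let $P_\sigma$ be the smallest convex union of chambers containing $\sigma+C$. Say that $\sigma$ is \textbf{below} $\sigma'$ if $P_\sigma\subset P_{\sigma'}$. Of two adjacent chambers, one is below the other, and their polytopes differ by exactly one thick wall.

For a typical $a$, let $\cC$ be the set of pairs $(\sigma,f)$, with $f\colon P_\sigma\to X$, such that $m_a^{P_{\sigma_1}}[f]>0$ for some $\sigma_1$ below $\sigma$. This then holds for all lower $\sigma_1$ as well, because only finitely many steps separate the polytopes involved. So $\cC$ depends only on the restriction of $a$ to any translate of $C$. Every such $f$ is the restriction of a typical marked flat, so the almost sure statements above apply to it.

Let $\sigma$ be adjacent to $\sigma'$ and below it. By Propositions~\ref{prop:product} and~\ref{prop:walls} and by $(*)$, each $(\sigma,f)\in\cC$ has exactly $q$ extensions $(\sigma',f')\in\cC$. They are distinguished by the image of any alcove of $\sigma'$ adjacent to $\sigma$. Declare these $q+1$ pairs to form a panel, of the type of $\sigma\cap\sigma'$. This makes $\cC$ a chamber system over $S$. It is connected, because every $f$ agrees with $a$ on $P_{\sigma_1}$ for $\sigma_1$ low enough.

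A spherical residue of $\Sigma'$ has a lowest chamber $\sigma$. A residue of $\cC$ lying over it consists of the extensions of a single pair $(\sigma,f)$. In rank two, apply Lemma~\ref{lem:link} with $Q=P_\sigma$, and with $F$ inside the face that defines the residue. By $(*)$, the extensions of $f$ correspond bijectively to the edges of $L$, and panels correspond to vertices. So $\cC$ has Coxeter type $W'$. In rank three, a gallery of reduced type issuing from $(\sigma,f)$ goes upwards at each step. The position of its end in $\Sigma'$ therefore determines the element of $W'$ represented by its type. By both parts of Theorem~\ref{thm:tits}, the universal $2$--cover of $\cC$ is a building $\tilde B$.

\emph{The building embeds.} Give $\tilde B$ its $\CAT(0)$ metric, and subdivide its chambers into alcoves as in $\Sigma$. The maps $f|_\sigma$ define a simplicial map $\tilde B\to X$ which is isometric on simplices. We claim that it embeds all links isometrically, distances being truncated at $\pi$. We argue by induction on the codimension.

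In codimension one the claim says that distinct alcoves with a common facet have distinct images, which we have seen. In higher codimension, the map between the links is locally isometric by induction. The link in $\tilde B$ is a spherical building, so any two of its points are joined by a geodesic of length at most $\pi$. The image of this geodesic is a local geodesic of length at most $\pi$ in a $\CAT(1)$ space, hence a geodesic. This proves the claim.

Thus $\tilde B\to X$ is locally isometric, and it is an isometric embedding by \cite[II.4.14]{BH99}. Its image is a sub-building $\omega_C(a)\in\Omega$ with chart $a$.

Let $P$ be a polytope containing a translate of $C$. Then $a|_P$ determines $\omega_C(a)$, so $m_a^P$ is carried by charts of $\omega_C(a)$. At each thick wall it makes $q$ equally likely choices, and the building offers exactly $q$. So $m^P_a$ is uniform.

\emph{Independence of $C$.} Let $C'$ be adjacent to $C$. Let $\Psi^+$ be the set of roots of $\Psi$ that are non-positive on $C$, and let $\alpha\in\Psi^+$ be the simple root separating $C$ from $C'$. Put $B=\omega_C(a)$ and $B'=\omega_{C'}(a)$. The boundary $Z$ of the convex set $B\cap B'$ is a closed $\pi$--convex subset of the spherical building $\partial B$. It contains the apartment $\mathsf A=\partial a(\Sigma)$.

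Call a panel of $\partial B$ \textbf{full} if all its chambers lie in $Z$. By convexity, if $Z$ contains a closed hemisphere of an apartment and one further point of it, then $Z$ contains the whole apartment. In particular, suppose that an apartment lies in $Z$, and that at one panel of a given wall $Z$ meets the interior of every chamber. Then all panels of that wall are full.

For $\beta\in\Psi^+\setminus\{\alpha\}$, each $H=H_\beta(i)$ contains translates of both $C$ and $C'$. So $m_a^H$ is carried by $B\cap B'$, and its support consists of all charts of $B$ extending $a|_H$. Hence the $\beta$--wall of $\mathsf A$ is full.

Now choose a simple root $\beta$ with $\langle\alpha,\beta\rangle=-1$. Consider a face of $\mathsf A$ of codimension two in the walls of $\alpha$ and $\beta$; for $d=2$ this is the empty face. Its link in $\partial B$ is a projective plane. The directions pointing into $Z$ form a $\pi$--convex subset of this plane, which is therefore closed under joining points and intersecting lines. As the walls of $\beta$ and $\alpha+\beta$ are full, the subset contains all points of two distinct lines. So it is the whole plane, and the $\alpha$--wall is full as well.

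Suppose that an apartment in $Z$ has only full panels. Every adjacent chamber lies in a second apartment that shares a hemisphere with the first. The second apartment lies in $Z$, and each of its walls has a panel in the shared hemisphere. So it too has only full panels. By induction $Z=\partial B$. Geodesics in $B$ extend to rays, so $B\subset B'$. By symmetry $B=B'$. The type functions agree because $a$ is a chart for both.

We may therefore write $\omega(a)$ for $\omega_C(a)$. By $(*)$, the restriction of $a$ to a wide polytope determines its restriction to a translate of some $C$. The remaining assertions follow.
\end{proof}

For $f\colon P\to X$, let $\Omega_f$ be the set of $\omega\in\Omega$ having a chart that extends $f$. For bounded $P$, let $n(P)$ be the number of thick walls meeting its interior. The uniform measure $u_\omega$ is given by $u_\omega[f]=q^{-n(P)}$ for $\omega\in\Omega_f$. The letter $\ch$ will denote simplicial isometric embeddings $\sigma_0\to X$. If $\omega\in\Omega_\ch$, we call $\ch$ a chamber of $\omega$.

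\begin{lemma}\label{lem:nu}
There is a $\Gamma$--invariant measure $\nu$ on $\Omega$, finite on each $\Omega_\ch$, with $m_0=\int u_\omega\,d\nu(\omega)$.
\end{lemma}

\begin{proof}
Let $\nu_\ch$ be the image of $m_0|_{[\ch]}$ under $a\mapsto\omega(a)$. Given the restriction of $a$ to a half-space bounded by a thick wall, $\omega(a)$ is known, and the next chamber is uniformly distributed among the $q$ available ones. By induction on the number of thick walls crossed, $m_0|_{[\ch]}=\int u_\omega|_{[\ch]}\,d\nu_\ch(\omega)$.

Let $\ch_1,\ch_1',\ch_2$ be three distinct chambers on a panel of type $s$. Restrict attention to those $\omega$ that contain all three. The image of $m_0$ restricted to $\{a|_{\sigma_0}=\ch_1,\ as|_{\sigma_0}=\ch_2\}$ is then $\nu_{\ch_1}/q$. Conditioning on the half-space that contains $s\sigma_0$ but not $\sigma_0$ shows that this image is unchanged when $\ch_1$ is replaced by $\ch_1'$.

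By thickness, $\nu_{\ch_1}$ and $\nu_{\ch_1'}$ thus agree on $\Omega_{\ch_1}\cap\Omega_{\ch_1'}$. Buildings are connected, and $X$ contains only countably many galleries. So any two of the measures $\nu_\ch$ agree where both are defined, and they glue to the required measure.
\end{proof}

It remains to close up the random building.

\begin{proposition}\label{prop:atom}
The measure $\nu$ is purely atomic, and its atoms are periodic.
\end{proposition}

\begin{proof}
Let $\omega$ be an atom. Its $\Gamma$--translates have equal mass and $\nu(\Omega_\ch)<\infty$, so only finitely many of them contain a given $\ch$. There are finitely many $\Gamma$--orbits of embeddings $\ch$. Hence the stabilizer of $\omega$ has finitely many orbits of chambers, and $\omega$ is periodic.

By Lemma~\ref{lem:inv} we may restrict $m_0$ to the set where $\omega(a)$ is not an atom. It therefore suffices to show that $\nu$ has at least one atom.

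\emph{The transverse entropy vanishes.} Let $K_R=\bigcap_{\alpha\in\Phi}H_\alpha(R)$, and put $\psi(R)=\EE(-\log\nu(\Omega_{a|K_R}))$. By Lemma~\ref{lem:nu},
\[
\Ent(K_R)=n(K_R)\log q+\psi(R).
\]
One passes from $K_R$ to $K_{R+1}$ in $|\Phi|$ steps. By Lemma~\ref{lem:facet}, a step has entropy $\log q+o(1)$ if its wall is thick, and $o(1)$ otherwise. So $\psi(R)=o(R)$, and Jensen's inequality gives
\begin{equation}\label{eq:subexp}
\EE\,\nu(\Omega_{a|K_R})\geq \exp(-o(R)).
\end{equation}

\emph{A spectral gap.} Consider the triples $(\omega,\ch,\omega')$ with $\omega\in\Omega_\ch$ and $\omega'\in\Omega$. Give them the measure $\nu\otimes\text{counting}\otimes\nu$. Let $\mathcal H$ be the $L^2$--space of the quotient by $\Gamma$, with weights $1/|\Gamma_\ch|$ as before. For $s\in S$, let $A_s$ be the orthogonal projection that averages over the $s$--panel of $\ch$ in $\omega$. Put $D_s=1-A_s$. The following estimate is of a standard kind; compare \cite{DJ02,FNW92}.

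If $s$ and $t$ commute, then so do $D_s$ and $D_t$, and $D_sD_t\geq0$. Otherwise we write $s\sim t$, and the $\{s,t\}$--residues are projective planes of order $q$. The incidence graph of such a plane has eigenvalues $\pm(q+1)$ and $\pm\sqrt q$. So the spectrum of $D_s+D_t$ lies in $\{0,1-\varepsilon,1+\varepsilon,2\}$, where $\varepsilon=\sqrt q/(q+1)<1/2$. Thus $(D_s+D_t)^2\geq(1-\varepsilon)(D_s+D_t)$, that is,
\[
D_sD_t+D_tD_s\geq-\varepsilon(D_s+D_t).
\]
The diagram of $W'$ is affine and simply laced, so there are positive integers $n_s$ with $\sum_{t\sim s}n_t=2n_s$. For $D=\sum n_sD_s$ we obtain
\[
D^2\geq(1-2\varepsilon)\sum n_s^2D_s\geq(1-2\varepsilon)D .
\]
Let $A=\sum n_sA_s/\sum n_s$. Its spectrum lies in $[0,\theta]\cup\{1\}$ for some $\theta<1$, and its fixed vectors are the functions that do not depend on $\ch$.

Let $\xi\in\mathcal H$ be the indicator of the condition $\omega'\in\Omega_\ch$. Let $\eta(\omega,\omega')$ be its projection to the fixed vectors. Then $\langle A^n\xi,\xi\rangle=\|\eta\|^2+O(\theta^n)$.

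On the other hand, $A^n$ is a convex combination of the operators that average over the chambers at Weyl distance $w$, for $w$ of length at most $n$. So $\langle A^n\xi,\xi\rangle$ is a convex combination of the numbers
\[
\EE\,\nu\big(\Omega_{a|\sigma_0}\cap\Omega_{aw|\sigma_0}\big).
\]
All the chambers $w\sigma_0$ involved lie in $K_R$ for some $R=O(n)$. By \eqref{eq:subexp}, $\langle A^n\xi,\xi\rangle\geq\exp(-o(n))$. We conclude that $\eta\neq0$.

\emph{An atom.} Choose $\tau\in\Lambda'$ on which no root of $\Phi$ vanishes. Let $\ch_n(a)$ be the restriction to $\sigma_0$ of the marked flat $x\mapsto a(x+n\tau)$. On $\Gamma\backslash(\cF\times\Omega)$, with the measure $m_0\otimes\nu$, let $\xi_n(a,\omega')$ be the indicator of the condition $\omega'\in\Omega_{\ch_n(a)}$. Both $m_0$ and $\omega(a)$ are invariant under $\tau$. So all the $\xi_n$ have the same $L^2$--norm, and the same inner product $\|\eta\|^2>0$ with $\eta(\omega(a),\omega')$. A bounded sequence in $L^2$ that tends to zero almost everywhere tends to zero weakly. Hence, for a set of pairs $(a,\omega')$ of positive measure, $\ch_n(a)$ is a chamber of $\omega'$ for infinitely many $n\geq0$. After a translation we may assume that $n=0$ is among them.

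Let $P_n$ be the hull of $\sigma_0\cup(\sigma_0+n\tau)$. These polytopes increase to a wide polytope $P_\infty$. Suppose that $\ch_0(a)$ and $\ch_n(a)$ are chambers of $\omega'$. Take a chart $b$ of $\omega'$ that extends $\ch_0(a)$ and whose image contains both chambers. The isometric embedding $b^{-1}a$ is defined on a convex set containing $\sigma_0$ and $\sigma_0+n\tau$, and it is the identity on $\sigma_0$. So $b=a$ on both chambers, and therefore on $P_n$. It follows that $\Omega_\infty(a)=\bigcap_n\Omega_{a|P_n}$ has positive $\nu$--measure for a set of $a$ of positive measure.

By Lemma~\ref{lem:nu}, the law of $\omega(a)$ given $a|_{P_n}$ is the normalized restriction of $\nu$ to $\Omega_{a|P_n}$. By martingale convergence, for almost every $a$ as above, its law given $a|_{P_\infty}$ is the normalized restriction of $\nu$ to $\Omega_\infty(a)$. By Proposition~\ref{prop:building} this law is a point mass. So $\nu$ has an atom.
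\end{proof}

\begin{theorem}\label{thm:main}
Let $m$ be an invariant measure for which almost every marked flat branches irreducibly. Then $m=\sum_\omega\lambda_\omega u_\omega$, where $\lambda_\omega>0$ and $\omega$ runs over countably many periodic sub-buildings, each with a family of charts.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:walls}, $m$ is a countable sum of measures of the form $m_0$. Apply Lemma~\ref{lem:nu} and Proposition~\ref{prop:atom} to each of them.
\end{proof}

\section{The closing theorems}

We use the theorem of \cite{Cio14}: a closed, co-compact, type-preserving group of automorphisms of a locally finite building contains a compact-by-$\ZZ^d$ subgroup, where $d$ is the dimension of a maximal flat. Applied to the stabilizer of a periodic sub-building, it shows that $\Gamma$ has a finite-by-$\ZZ^d$ subgroup, and hence contains $\ZZ^d$. So it suffices to produce periodic sub-buildings.

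For a probability measure $u$ on $\cF$, the measure $\bar u=\sum_{g\in\Gamma}g_*u$ is $\Gamma$--invariant and satisfies $\EE1=1$. The measures with these two properties form a compact set for convergence on the sets $[f]$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $B$ be a sub-building, and let $a_0$ be a marked flat onto one of its apartments. Branching cannot occur inside a $d$--simplex of $X$. So the walls of $B$ pull back under $a_0$ to walls of $\Sigma$, which we call $B$--walls. They are the walls of an affine Weyl group $W_1$, whose root system $\Psi_1\subset\Phi$ is irreducible of rank $d$.

Fix a chamber $\sigma_1$ of $W_1$. The charts of $B$ that agree with $a_0$ on $\sigma_1$ are marked flats. Let $u$ be the probability measure on them that makes a uniform choice at each $B$--wall. Let $u_\tau$ be its translate by $\tau\in W_1\cap\Lambda$.

Fix a positive system $\Phi^+$. Consider a step from a bounded polytope $P$ across a $B$--wall $\partial H$, where $H=H_\alpha(i)$ and $\alpha\in\Phi^+$. If $\alpha(\tau)$ is large, then $\sigma_1\subset H+\tau$. As $B$ is thick, we then have
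\begin{equation}\label{eq:half}
u_\tau[f']\leq\tfrac12\,u_\tau[f'|_P]\qquad\text{for all } f'\colon P^\alpha\to X.
\end{equation}
Average the measures $\bar u_\tau$ over F\o lner sets of $W_1\cap\Lambda$ on which all positive roots tend to infinity, and let $m'$ be a limit point. It is invariant under $\Gamma$ and $W_1\cap\Lambda$, and it satisfies \eqref{eq:half} for all such steps. Letting $P$ increase to $H$, we find that $k_H\geq2$ almost surely for $m'$.

Let $m$ be the average of the finitely many $\Lambda$--translates of $m'$. Since $m'$ is bounded by a multiple of $m$, an alcove determined by $a|_H$ under $m$ is also determined under $m'$. So, with respect to $m$, we have $\Psi(a)\supset\Psi_1\cap\Phi^+$ for $m'$--almost every $a$. The invariant set of marked flats that branch irreducibly thus has positive measure. Restrict $m$ to it, using Lemma~\ref{lem:inv}, and apply Theorem~\ref{thm:main}.
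\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\alpha,\beta$ be simple roots, and put $\gamma=\alpha+\beta\in\Lambda$. Let $R_n=\{0\leq\alpha\leq n,\ 0\leq\beta\leq n\}$, the rhombus with long diagonal $[0,n\gamma]$. Up to a bounded factor, $N(n)$ is the number of $\Gamma$--orbits of maps $a|_{R_n}$. We first construct an invariant measure with
\begin{equation}\label{eq:var}
h_\alpha+h_\beta+2h_\gamma\geq\log\rho_{\rm rh}.
\end{equation}
This is the usual argument for the variational principle.

Let $n$ run through a sequence realizing $\rho_{\rm rh}$. Choose one marked flat for each orbit of maps $a|_{R_n}$, and let $u_n$ be equidistributed on these flats. For the measure $\bar u_n$ we have $\Ent(R_n)\geq\log N(n)-O(1)$. Each step has bounded entropy, so $\Ent(R_n+v)\geq\log N(n)-O(\sqrt n)$ for all $v\in\Lambda$ with $|v|\leq\sqrt n$. For fixed $r$, the chain rule and the monotonicity of conditional entropy give
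\[
\Ent(R_n+v)\leq O(r)+\sum_{j=0}^{n-r-1}\Ent\big(R_{r+1}+v+j\gamma\,\big|\,R_r+v+j\gamma\big).
\]
Average the translates of $\bar u_n$ by $v+j\gamma$, over $|v|\leq\sqrt n$ and $0\leq j<n$, and let $m$ be a limit point. It is an invariant measure. The quantity $\Ent(R_{r+1}|R_r)$ is concave and continuous in the measure, so for $m$ it is at least $\log\rho_{\rm rh}$, for every $r$.

The rhombi $R_r-r\gamma$ increase to $Q=H_\alpha(0)\cap H_\beta(0)$. So $\Ent(R_{r+1}|R_r)$ converges to $\Ent(Q+\gamma|Q)$. By Proposition~\ref{prop:product} this equals $h_\alpha+h_\beta+2h_\gamma$, and \eqref{eq:var} follows.

Now cut $m$ into invariant pieces according to $\Psi(a)$ and, where $a$ branches irreducibly, according to the integers $(q,e)$ of Proposition~\ref{prop:walls}. By Lemma~\ref{lem:inv}, the left side of \eqref{eq:var} is an average of its values on the pieces. So \eqref{eq:var} holds for one of the pieces.

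For every invariant measure and every root $\delta$ we have
\[
nh_\delta=\Ent\big(H_\delta(n)\,\big|\,H_\delta(0)\big)\leq\log M(n),
\]
so $h_\delta\leq\log\rho_{\rm st}$. If the flats of our piece did not branch irreducibly, at most one of $h_\alpha,h_\beta,h_\gamma$ would be non-zero. Then \eqref{eq:var} would give $\rho_{\rm rh}\leq\rho_{\rm st}^2$, contrary to the hypothesis.

Theorem~\ref{thm:main} therefore provides a periodic sub-building with parameters $(q,e)$. On our piece every root has entropy $(\log q)/e$, so $\rho_{\rm rh}\leq q^{4/e}$. Conversely, a rhombus of side $n$ in this building is crossed by $4n/e+O(1)$ of its walls. Hence $N(n)$ is at least a constant multiple of $q^{4n/e}$, and $\rho_{\rm rh}=q^{4/e}$.
\end{proof}

\end{document}
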